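\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{art}[thm]{}
\numberwithin{equation}{thm}
\def\P{{\mathbb P}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\newcommand{\Xcal}{{\mathscr X}}\newcommand{\Ccal}{{\mathscr C}}
\newcommand{\Acal}{{\mathscr A}}\newcommand{\Hcal}{{\mathscr H}}
\newcommand{\CH}{{\rm CH}}\newcommand{\ch}{{\rm ch}}
\newcommand{\gr}{{\rm gr}}\newcommand{\pt}{{\rm pt}}

\title{A Hodge index theorem for arithmetic cycles of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gillet and Soul\'e have conjectured a Hodge index theorem for arithmetic Chow groups. We prove its non-archimedean part in semidefinite form: on any regular projective scheme over a ring of $p$-adic integers, the intersection form on primitive vertical cycles has the predicted sign. Neither semistable reduction nor the standard conjectures are assumed. We deduce the Hodge index inequality, in every codimension and on every regular projective arithmetic variety, for cycles with algebraically trivial generic fibre. For divisors, this is the inequality of Faltings, Hriljac and Moriwaki. For large classes of varieties with trivial Griffiths groups, we obtain the inequality for all primitive arithmetic cycles.
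\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Faltings \cite{Fa} and Hriljac \cite{Hr} showed that Arakelov's pairing on an arithmetic surface has the signature familiar from projective surfaces. Their proof combines three positivity statements, for the N\'eron--Tate height, for the Dirichlet integral at infinity, and for vertical divisors at the finite places (Zariski's lemma). Moriwaki \cite{Mo} and Yuan--Zhang \cite{YZ} extended the theorem to divisors in any dimension.

Let $\Xcal$ be a regular scheme, flat and projective over $\Z$, with generic fibre $X$ of pure dimension $n$. Let $L$ be an ample line bundle on $\Xcal$ with a hermitian metric of positive curvature and arithmetic first Chern class $\hat L$. We fix $p\geq 1$ with $k:=n+1-2p\geq 0$ and put
\[
Q(x):=(-1)^p\,\widehat{\deg}\,(\hat L^{k}x^2)\qquad (x\in\widehat{\CH}{}^p(\Xcal)_\R).
\]
Gillet and Soul\'e \cite{GS3} conjectured that, after scaling the metric, $Q$ is positive definite on the kernel of $\hat L^{k+1}$.

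At infinity, the required positivity was proved by K\"unnemann \cite{Ku2} by means of the K\"ahler identities. One would like to treat the finite places in the same way. This is the aim of the non-archimedean Arakelov theory of Bloch--Gillet--Soul\'e \cite{BGS1}, which uses models, and of the theory of $\delta$-forms of Gubler--K\"unnemann \cite{GK}, which uses Berkovich spaces and computes local heights with respect to divisors. Positivity in higher codimension was obtained by Bloch--Gillet--Soul\'e \cite{BGS2} and K\"unnemann \cite{Ku4} under two assumptions: the model is strictly semistable, and the strata of its special fibre satisfy Grothendieck's standard conjectures. Zhang \cite[Conjecture 1.1.4(2)]{Zh} conjectured it for all regular models. We prove the inequality without these assumptions (see Theorem \ref{local}).

\begin{thm}\label{A}
Let $v$ be a prime. Let $\Xcal$ be regular, flat and projective of relative dimension $n$ over $\Z_v$, and let $L$ be ample on $\Xcal$. Let $g$ be a cycle of codimension $p$ supported in the special fibre. If $L^{k+1}g$ vanishes in the $\ell$-adic cohomology of the geometric special fibre for some $\ell\neq v$, then
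\[
(-1)^p\deg(L^kg^2)\geq 0.
\]
Equality holds if and only if $g$ is orthogonal to all vertical cycles of codimension $n+1-p$.
\end{thm}

We return to $\Xcal$ over $\Z$. Let $\Acal^p\subseteq\widehat{\CH}{}^p(\Xcal)_\R$ be the space of classes whose generic fibre is a real combination of cycles which are algebraically trivial over $\overline\Q$. In Section \ref{sec global}, we extend the theorem of Faltings and Hriljac to every codimension.

\begin{thm}\label{B}
If $x\in\Acal^p$ and $\hat L^{k+1}x=0$, then $Q(x)\geq 0$. Equality holds if and only if $x$ is orthogonal to $\Acal^{n+1-p}$. In this case, the curvature form of $x$ is zero, and so is its Abel--Jacobi class in $J^{2p-1}(X(\C))\otimes_\Z\R$.
\end{thm}

In Section \ref{sec GS}, we allow classes with non-trivial cohomology.

\begin{thm}\label{C}
Assume that, with rational coefficients, homological and algebraic equivalence agree on $X_{\overline\Q}$ in codimensions $p$ and $n+1-p$, and that algebraic classes of codimension $p$ have algebraic Lefschetz components. If the metric of $L$ is multiplied by a sufficiently small constant, then $Q\geq 0$ on the whole kernel of $\hat L^{k+1}$.
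\end{thm}

For example, this applies in codimension two to every regular model of a rationally connected variety or of a uniruled threefold.

These results fall short of the full conjecture in two respects. We do not show that the classes with $Q(x)=0$ are zero, and Theorem \ref{B} says nothing about non-zero elements of the Griffiths group of $X$.

We now explain the proof of Theorem \ref{A}. In Section \ref{sec eigen}, we show that an algebraic class cannot act on a primitive cohomology class with an imaginary quadratic eigenvalue. Otherwise, Deligne's hard Lefschetz theorem would fail on an auxiliary variety. In Section \ref{sec mot}, we use this to attach to each smooth projective variety over an algebraic closure of a finite field a real algebra with the Hodge--Riemann relations. It is built from Andr\'e's motivated classes \cite{An} and replaces the standard conjectures in our argument. Note that the standard conjecture of Hodge type is known for surfaces and, modulo numerical equivalence, for abelian fourfolds \cite{Anc}. It has been announced for all abelian varieties in \cite{OA}. We need arbitrary varieties.

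After an alteration, the model is semistable, but $L$ is only nef. In Section \ref{sec lin}, we perturb it to an ample class $L+t\eta$, as de Cataldo and Migliorini \cite{dCM} do for complex varieties. The main point is that the Laplacian of the special fibre has a spectral gap which is uniform as $t\to0$. In Section \ref{sec local}, this allows us to pass to the limit.

\medskip
\centerline{\sc Notations and Terminology}
\medskip

We denote by $\kappa$ an algebraic closure of a finite field. A \emph{polarized variety} is a connected smooth projective variety $X$ over $\kappa$ with an ample rational divisor class $L$. Products carry the sum of the polarizations. We write $H^*(X)$ for $\ell$-adic cohomology and we trivialize Tate twists. A class is \emph{algebraic} if it is a rational combination of cycle classes.

By the hard Lefschetz theorem \cite[4.1.1]{De2}, $L$ is the raising operator of an action of $\mathfrak{sl}_2$ on $H^*(X)$. We denote the lowering operator by $\Lambda$ and we put $w:=e^Le^{-\Lambda}e^L$. If $x$ is primitive of weight $-m$, then
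\[
w(L^ix/i!)=(-1)^iL^{m-i}x/(m-i)!.
\]
For $z\in H^{2p}(X)$, we put $q(z):=(-1)^p\int_Xz\cdot wz$. Both $w$ and $q$ are multiplicative for exterior products.

\section{Eigenvalues of algebraic classes}\label{sec eigen}

In this section, $(X,L)$ is a polarized variety of dimension $n$. We deduce a first sign condition from the hard Lefschetz theorem.

\begin{art}\label{eigen}
Let $\psi\in H^j(X)\otimes\overline\Q_\ell$ be non-zero and primitive, and let $m:=n-j$. Assume that $\gamma$ is an algebraic class of codimension $m$ with
\[
\gamma\psi=\lambda L^m\psi\qquad(\lambda\in\overline\Q_\ell).
\]
We replace $X$ by $X\times\P^1$ and $\gamma$ by $\gamma\times\pt$. This multiplies $\lambda$ by a positive rational number, and now $m\geq1$ and $\gamma^2=0$. Hence all homogeneous elements of $\Q[L,\gamma]$ of codimension $>m$ annihilate $\psi$.

A positive multiple of $\gamma$ is the Chern character of an element of $K_0(X)$. Every vector bundle is a quotient of a direct sum of line bundles with classes in $\Q L$. Replacing the negative part by such a kernel and then twisting, we find an ample vector bundle $V$ of rank $e\geq2$ with $\ch(V)\in\Q[L,\gamma]$ such that $\gamma$ has a positive coefficient in $\ch_m(V)$.

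Let $\pi:Y=\P(V)\to X$ be the bundle of quotient lines, $\xi$ its ample tautological class and $d:=\dim Y-j=m+e-1$. We have $\pi_*\xi^{e-1+i}\in\Q L^i$ for $i<m$ and $\pi_*\xi^d=aL^m+b\gamma$ with $a\in\Q$ and $b\in\Q_{>0}$. A homogeneous $y\in\Q[L,\gamma,\xi]$ of codimension $>d$ annihilates $\psi$. In codimension $d$, we have
\[
y\psi=\varphi(y)\,\xi^{e-1}L^m\psi
\]
with $\varphi(y)\in\Q+\Q\lambda$. In particular,
\begin{equation}\label{phi}
\varphi\bigl((\xi+tL)^d\bigr)=P(t)+b\lambda,
\end{equation}
where $P\in\Q[t]$ has degree $m$ and $P(0)=a$.
\end{art}

\begin{prop}\label{key}
In \ref{eigen}, $\lambda^2$ is not a negative rational number.
\end{prop}

\begin{proof}
Assume the contrary and embed the imaginary quadratic field $E:=\Q(\lambda)$ into $\C$. Choose a rational $t_0\geq0$ with $P'(t_0)\neq0$ and put $A:=\xi+t_0L$. The logarithmic derivative of \eqref{phi} at $t_0$ is not real. Hence there is $D\in\Q L+\Q A$ such that
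\[
G(t):=\varphi((A+tD)^d)/\varphi(A^d)=1+i\mu t+\dots\in E[t]
\]
with $\mu\in\R\setminus\{0\}$. Scaling $D$ by a rational number, we make $\mu$ slightly larger than $\pi$.

We consider the equation
\begin{equation}\label{moment}
\int_{-1}^1r(t)F(t)\,dt=0,\qquad r(t):=1+\beta t-\alpha t^2,
\end{equation}
in real unknowns $\alpha,\beta$. For $F=e^{i\pi t}$, the integrals of $F$, $tF$, $t^2F$ are $0$, $2i/\pi$, $-4/\pi^2$. For $F=e^{i\mu t}$, the first integral is $2\sin(\mu)/\mu<0$. So there is a unique solution, and it has $\beta=0$ and small $\alpha>0$. The polynomials $G_N(t):=G(t/N)^N$ converge to $e^{i\mu t}$ uniformly on $[-1,1]$. For large $N$ and $F=G_N$, we conclude that \eqref{moment} has a unique solution, with $\alpha>0$ and $r>0$ on $[-1,1]$. This solution is rational, since the coefficients lie in $E$ and $[E:\Q]=2$. We may also assume that $A+tD/N$ is ample for $|t|\leq1$.

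Let $S$ be the square of an elliptic curve, with fibre classes $f_1,f_2$ and diagonal $\Delta$. The class
\[
C_t:=\alpha^{-1}f_1+(1+\beta t)f_2+t(\Delta-f_1-f_2)
\]
satisfies $C_t^2=2r(t)/\alpha>0$ and $C_t(f_1+f_2)>0$, so it is ample for $|t|\leq1$. On $Z:=Y^N\times S$, we put
\[
B_t:=\sum_{i=1}^N{\rm pr}_i^*(A+tD/N)+C_t,\qquad \Psi:=\psi^{\otimes N}\otimes1,\qquad M:=Nd+2.
\]
A product of more than $M$ classes $B_t$ annihilates $\Psi$, and $B_t^M\Psi$ is $r(t)G_N(t)$ times a class independent of $t$. Let $h_M$ be the complete symmetric polynomial of degree $M$ in $B_{-1},B_1$. Then \eqref{moment} gives
\[
h_M\Psi=\frac{M+1}2\int_{-1}^1B_t^M\Psi\,dt=0.
\]
After scaling all $B_t$ by a positive integer, $B_{\pm1}$ are classes of ample line bundles. Let $W\to Z$ be the $\P^1$-bundle of their direct sum, with ample tautological class $\zeta$. From $(\zeta-B_{-1})(\zeta-B_1)=0$, we get
\[
\zeta^{M+1}\Psi=\zeta h_M\Psi-B_{-1}B_1h_{M-1}\Psi=0.
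\]
But $\Psi$ is non-zero of degree $Nj$ and $M+1=\dim W-Nj$. This contradicts the hard Lefschetz theorem on $W$.
\end{proof}

\begin{cor}\label{sign}
Let $u\in H^{2p}(X)$ be primitive. If $wu$ is algebraic and $q(u)\in\Q$, then $q(u)\geq0$.
\end{cor}

\begin{proof}
For $p=0$, the class $u$ is a rational constant and the claim is clear. Let $p\geq1$. On $X':=(\P^1\times\P^1)^p$, the exterior product $u'$ of the differences of the two rulings is primitive and algebraic, with $wu'=u'$ and $q(u')=2^p$. On $X\times X'$, we take
\[
\psi:=u\times1+c\,(1\times u'),\qquad\gamma:=wu\times u'
\]
with $c\in\overline\Q_\ell$. Here $m=n$, and
\begin{align*}
(-1)^p\gamma\psi&=c\,q(u')\,wu\times\pt+q(u)\,\pt\times u',\\
L^n\psi/n!=w\psi&=q(1_{X'})\,wu\times\pt+c\,q(1_X)\,\pt\times u'.
\end{align*}
If $q(u)<0$, then these classes are proportional for a suitable $c$, and $\lambda^2$ is a positive rational multiple of $q(u)$. This contradicts Proposition \ref{key}.
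\end{proof}

\section{Real algebras of motivated classes}\label{sec mot}

In this section, we enlarge the ring of algebraic classes so that $\Lambda$ acts on it, and then we pass to real coefficients. The larger ring is a presentation of Andr\'e's ring of motivated classes \cite{An} by fractions.

\begin{definition}
A \emph{denominator} is a primitive class $u$ of even degree on a polarized variety such that $wu$ is algebraic and $q(u)\in\Q^\times$. By Corollary \ref{sign}, we have $q(u)>0$. Let $A^p(X)$ be the set of $z\in H^{2p}(X)$ such that $z\times wu$ is algebraic for some denominator $u$.
\end{definition}

Exterior products of denominators are denominators. Hence the $A^p(X)$ are $\Q$-vector spaces containing the algebraic classes. They are stable under exterior products and under algebraic correspondences, and therefore under cup products and composition. We put $R:=A^0(\pt)\subseteq\Q_\ell$. Then $A^*(X)$ is an $R$-algebra with an $R$-valued degree.

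\begin{lem}\label{cramer}
The operators $\Lambda$ and $w$ and the projectors of the Lefschetz decomposition preserve $A^*(X)$.
\end{lem}

\begin{proof}
They are rational non-commutative polynomials in $L$, the K\"unneth projectors and the inverses of the maps $L^{n-j}:H^j\to H^{2n-j}$ \cite[1.4]{Kl}. The K\"unneth projectors are algebraic over $\kappa$ \cite{KM}. So it is enough to show that these inverses belong to $A^*(X\times X)$. We use Cramer's rule.

Let $V$ be the sum of the $H^j(X)$ with $j\leq n$ of a fixed parity, and let $V'$ be the sum of the dual spaces $H^{2n-j}(X)$. We may assume $b:=\dim V>0$. Choose dual homogeneous bases $(e_i)$, $(e_i')$, and let $\omega,\omega'\in H^*(X^b)$ be the alternating sums formed from them. The isomorphism $\theta:=\oplus L^{n-j}:V\to V'$ and the identity of $V$ are algebraic tensors $\theta\in V'\otimes V'$ and $\iota\in V'\otimes V$. Alternation is induced by an algebraic correspondence. We apply it to two groups of $b$ factors $V'$ in $\theta^{\otimes b}$ and in $\iota\otimes\iota\otimes\theta^{\otimes(b-1)}$. This shows that
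\[
\Theta:=\det(\theta)\,\omega'\otimes\omega'\qquad\text{and}\qquad\theta^{-1}\otimes\Theta
\]
are algebraic. Since $\Lambda$ preserves $V$ and is nilpotent, $\omega$ is primitive. On each Lefschetz component of $V$, the maps $w$ and $\theta$ differ by a non-zero rational factor. Hence $w\omega=c\det(\theta)\omega'$ with $c\in\Q^\times$. The primitive class $u:=\det(\theta)^{-1}\omega\otimes\omega$ satisfies $wu=c^2\Theta$ and $q(u)=\pm c^2b!^2$. It is the required denominator.
\end{proof}

\begin{prop}\label{character}
There is a ring homomorphism $\rho:R\to\R$ with $\rho(q(z))\geq0$ for all polarized varieties $X$ and all $z\in A^p(X)$.
\end{prop}

\begin{proof}
Let $T\subseteq R$ be the set of finite sums of such numbers $q(z)$. It is closed under sums and products, and it contains all squares and hence $\Q_{\geq0}$.

\emph{First step: We have $-1\notin T$.} Otherwise, Lemma \ref{cramer} gives $-1=\sum c_iq(z_i)$ with $c_i\in\Q_{>0}$ and primitive $z_i$. Let $u$ be a common denominator of the $wz_i$. We multiply $z_i$ by $u$ and by a class $u'$ as in Corollary \ref{sign}. This yields primitive classes $u_i$ of a common degree $2p>0$ on polarized varieties $X_i$, with $wu_i$ algebraic, such that a positive rational combination of the $q(u_i)$ equals $-q(u)$. Positive rational numbers are sums of squares. After repeating and rescaling the $u_i$, we may therefore assume $\sum q(u_i)/q(1_{X_i})=-q(u)$. On $\prod X_i$, the class $y:=\sum{\rm pr}_i^*u_i$ is primitive, $wy$ is algebraic and
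\[
q(y)=-q(u)\prod q(1_{X_i})\in\Q_{<0}.
\]
This contradicts Corollary \ref{sign}.

\emph{Second step: For $c\in R$, there is an integer $N$ with $N\pm c\in T$.} Let $u\in H^{2r}(X)$ be a denominator of $c$. If $r=0$, then $c\in\Q$. Otherwise, the classes $\psi:=u\times1+1\times u$ and $\gamma:=\pm(c\,wu)\times wu$ on $X\times X$ are as in \ref{eigen}, where $\lambda=\pm c_0c$ with $c_0\in\Q^\times$. Moreover, $\psi\in A^r$ by Lemma \ref{cramer}, and $q(\psi)\in\Q_{>0}$. On the polarized variety $(Y,\xi)$ of \ref{eigen}, the class $\psi$ is still primitive, and its value of $q$ is a positive rational multiple of $a+b\lambda$. So $a+b\lambda\in T$. Using both signs, we get the claim.

By the first step, there is a homomorphism from $R$ to an ordered field which is non-negative on $T$ (the Artin--Schreier theorem for rings, see \cite[\S2.5]{Ma}). By the second step, each of its values is bounded by an integer. Taking standard parts, we get $\rho$.
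\end{proof}

\begin{definition}
A \emph{Lefschetz space of dimension $n$} is a finite-dimensional real vector space $U=\bigoplus_{p=0}^nU^p$ with a non-degenerate symmetric form $\langle\,,\rangle$ which pairs $U^p$ with $U^{n-p}$. A symmetric operator $A$ of degree one \emph{polarizes} $U$ if it is the raising operator of an action of $\mathfrak{sl}_2$ for which $U^p$ has weight $2p-n$, and if
\[
(x,y):=(-1)^p\langle x,wy\rangle
\]
is positive definite on every $U^p$. We take the $U^p$ to be mutually orthogonal and we denote adjoints by $\dagger$. Then $A^\dagger=\Lambda$ and $|\langle x,y\rangle|\leq\|x\|\,\|y\|$.
\end{definition}

\begin{art}
We fix $\rho$. Let $N(X)$ be the quotient of $A^*(X)\otimes_{R,\rho}\R$ by the kernel of the intersection pairing. It is finite-dimensional, because Gram determinants of size $>\dim H^*(X)$ vanish in $R$. By the projection formula, products, pull-backs and push-forwards descend to these quotients. Every algebraic cohomology class has an image in $N(X)$, and intersection numbers of such classes are unchanged. We extend $N$ additively to disjoint unions.
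\end{art}

\begin{prop}\label{package}
Every ample real divisor class $A$ polarizes $N(X)$.
\end{prop}

\begin{proof}
For rational $A$, this follows from Lemma \ref{cramer} and Proposition \ref{character}, since $(\,,)$ is semidefinite and non-degenerate. In general, we use induction on $n$ and write $A=\sum a_iH_i$ with $a_i>0$ and smooth very ample divisors $H_i$. Let $2p<n$ and $x\in N^p(X)$ with $A^{n-2p}x=0$. Then each $x|_{H_i}$ is primitive and $\sum a_i\int_{H_i}x^2A^{n-2p-1}=0$. By induction, $x|_{H_i}=0$. Hence $H_ix=0$, and the rational case gives $x=0$. So all real ample classes satisfy hard Lefschetz. Positivity follows by continuity.
\end{proof}

\section{K\"ahler identities for degenerating polarizations}\label{sec lin}

This section is linear algebra. It is modelled on the strata of a semistable fibre. The identities in Lemma \ref{kaehler} are of the kind used in \cite{GN,BGS2,Ku4}. Our goal is to control them at the boundary of the ample cone.

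\begin{art}\label{system}
A \emph{system} consists of Lefschetz spaces $U_m$ of dimension $n+1-m$ for $m\geq1$, and maps $\delta:U_m\to U_{m+1}$ of degree zero with transposes $\tau$, such that
\[
\delta^2=0,\qquad\delta\tau+\tau\delta=0\ \text{ on $U_m$ for $m\geq2$}.
\]
An \emph{operator} on the system is a family of symmetric operators of degree one commuting with $\delta$, and hence with $\tau$.

Let $A$ be an operator which polarizes all $U_m$. Then $\delta$ and $\tau$ are highest weight vectors of weight one for $\mathfrak{sl}_2$. Such a vector $f$ satisfies $w^{-1}fw=[\Lambda,f]$. From the definition of $(\,,)$, we get
\begin{equation}\label{KI}
\delta^\dagger=[\Lambda,\tau],\qquad\tau^\dagger=-[\Lambda,\delta].
\end{equation}
We put $Z_m:=\ker\delta\cap\ker\tau^\dagger\subseteq U_m$ and $K:=Z_2\cap\delta U_1$. We also put $\Hcal_1:=Z_1$ and $\Hcal_m:=\ker\delta\cap\ker\delta^\dagger\subseteq U_m$ for $m\geq2$.
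\end{art}

\begin{lem}\label{kaehler}
The spaces $\Hcal_m$ and $K$ are stable under $\mathfrak{sl}_2$. We have
\[
\ker(\delta|U_1)=\Hcal_1\oplus\tau\delta U_1,\qquad\delta U_1=K\oplus\delta\tau U_2,
\]
and $\|\tau y\|=\|\delta^\dagger y\|$ for $y\in K$.
\end{lem}

\begin{proof}
By \eqref{KI}, each of the pairs $\delta,\tau^\dagger$ and $\tau,\delta^\dagger$ spans a representation of $\mathfrak{sl}_2$. So the common kernel of each pair is stable. Applying $[\Lambda,\cdot]$ to $\delta\tau+\tau\delta=0$, we get
\[
\delta\delta^\dagger+\delta^\dagger\delta=\tau\tau^\dagger+\tau^\dagger\tau\quad\text{on $U_m$ for $m\geq2$}.
\]
This proves the last claim and shows that $\Hcal_m$ is the intersection of the two common kernels. The space $K$ is the orthogonal complement of $\Hcal_2$ in $Z_2$, so it is stable as well.

We have $\tau\delta U_m\subseteq\ker\delta$ for all $m\geq1$. An element $u\in\ker\delta$ is orthogonal to $\tau\delta U_m$ if and only if $\delta^\dagger\tau^\dagger u=0$. Since $\tau^\dagger u=\delta\Lambda u$, this means $\tau^\dagger u=0$. Hence $\ker\delta=Z_m\oplus\tau\delta U_m$. The cases $m=1,2$ give the two decompositions.
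\end{proof}

\begin{art}\label{nef}
From now on, $L,\eta,M_1,\dots,M_s$ are commuting operators on the system. We assume that $L+\sum\varepsilon_iM_i+t\eta$ polarizes all $U_m$ whenever $|\varepsilon_i|\leq1$ and $t>0$.

Let $U$ be one of the $U_m$, of dimension $d$. Let $W$ be the monodromy filtration of $L$ on $U$, centred at $0$. Then $L$ and $\eta$ induce maps $\bar L:\gr_j\to\gr_{j-2}$ and $\bar\eta:\gr_j\to\gr_j$. We use the following results of Cattani, Kaplan and Schmid.
\begin{itemize}
\item[(a)] We have $M_iW_j\subseteq W_{j-2}$.
\item[(b)] For $j\geq0$, the kernel of $\bar L^{j+1}$ on $\gr_jU$, with the form $\langle x,\bar L^jy\rangle$, is a Lefschetz space of dimension $d-j$ polarized by $\bar\eta$.
\end{itemize}
Indeed, give $U^p$ the Hodge type $(d-p,d-p)$. This mixed Hodge structure is polarized by the open cone spanned by $L+M_i$, $L-M_i$ and $\eta$, so it defines a nilpotent orbit \cite[\S4]{CKS}, \cite{Ca}. Then (a) follows from the constancy of the monodromy filtration on open faces \cite[Theorem 3.3]{CK}, and (b) describes the orbit induced on the primitive graded pieces \cite{CK,CKS}. An algebraic treatment is given in \cite{AHL}.

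By (b), $\gr\,U$ carries commuting actions of $\mathfrak{sl}_2$ with raising operators $\bar L$ and $\bar\eta$, and $\bar L+\bar\eta$ polarizes it. The weight of $\gr_jU^p$ for $\bar\eta$ is $c=j+2p-d$. We define a filtration $P$ by $P_cU^p:=U^p\cap W_{c+d-2p}$. Then $L$ and the $M_i$ preserve $P$, and $\eta P_c\subseteq P_{c+2}$. A class of weight $c>0$ is divisible by $\bar\eta^c$, and hence
\begin{equation}\label{low}
U^0\subseteq P_0,\qquad U^1\subseteq P_1.
\end{equation}
We write $\|\ \|_t$ for the norm defined by $A_t:=L+t\eta$. All estimates below are for $t\to0$.
\end{art}

\begin{lem}\label{norms}
A vector in $P_c$ has norm $O(t^{-c/2})$. A linear map between the spaces $U_m$ which preserves $P$ has operator norm $O(1)$.
\end{lem}

\begin{proof}
We split $P$ compatibly with the grading and we let $g_t$ act by $t^{-c/2}$ on the $c$-th summand. Then $g_tA_tg_t^{-1}$ tends to $\bar L+\bar\eta$. Since $\langle P_c,P_{c'}\rangle=0$ for $c+c'<0$, the form $\langle g_t^{-1}x,g_t^{-1}y\rangle$ tends to the form on $\gr\,U$. The limit is polarized. So $\|x\|_t$ is uniformly comparable to $\|g_tx\|$ for any fixed norm, which gives both claims.
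\end{proof}

\begin{prop}[Spectral gap]\label{gap}
There is a constant $C$ such that $\|y\|_t\leq C\|\delta^\dagger y\|_t$ for all $y\in\delta U_1$ and all small $t>0$.
\end{prop}

\begin{proof}
The maps $\delta,\tau$ commute with $L$ and hence preserve $W$. The induced maps $\bar\delta,\bar\tau$ make $(\gr\,U_m)$ a system polarized by $\bar L+\bar\eta$. They and their adjoints commute with the $\mathfrak{sl}_2$ of $\bar L$. So the spaces $\overline\Hcal_m$ of this system are stable under that algebra. By Lemma \ref{kaehler}, they are also stable under the diagonal $\mathfrak{sl}_2$, and hence under the $\mathfrak{sl}_2$ of $\bar\eta$.

We consider the spectral sequence of the complex $(U_\bullet,\delta)$ filtered by $W$. Its $E_1$-terms are $\overline\Hcal_m$ for $m\geq2$ and $\overline\Hcal_1\oplus\bar\tau\bar\delta(\gr\,U_1)$ for $m=1$. The last summand is stable under $\bar\eta$ and consists of permanent cycles, since $\delta\tau\delta=0$. We divide by it. Then all $E_1$-terms are representations of the $\mathfrak{sl}_2$ of $\bar\eta$.

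The differential $d_r$ commutes with $\bar\eta$ and changes the weight $c$ by $1-r$. Thus $d_1$ is a map of representations, and the $E_2$-terms are again representations. A map of negative weight which commutes with the raising operator is zero. Hence $d_r=0$ for $r\geq2$, as in Deligne's criterion \cite{De1}.

It follows that any $u\in W_iU_1$ with $\delta u\in W_{i-2}$ is congruent to a cocycle modulo $W_{i-1}$. By induction, $\delta U_1\cap W_j\subseteq\delta(W_{j+1})$, which means $\delta U_1\cap P_c\subseteq\delta(P_c)$. We obtain a linear map $s:U_2\to U_1$ which preserves $P$ and satisfies $\delta sy=y$ on $\delta U_1$. Lemma \ref{norms} gives
\[
\|y\|_t^2=(sy,\delta^\dagger y)_t\leq C\|y\|_t\|\delta^\dagger y\|_t.\qedhere
\]
\end{proof}

\begin{thm}\label{linear}
Let $g\in U_1^{p-1}$, $g'\in U_1^{n-p}$ and $k=n+1-2p\geq0$. Assume that $x:=-\tau\delta g$ and $x':=-\tau\delta g'$ lie in $\R[M_1,\dots,M_s]\cdot U_1^0$ and that $L^{k+1}x=0$. Then $(-1)^p\langle g,L^kx\rangle\geq0$. In case of equality, $\langle g,x'\rangle=0$.
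\end{thm}

\begin{proof}
By \eqref{low} and \ref{nef}(a), we have $x,x'\in P_0$ and $\eta x\in P_1$. Lemma \ref{norms} shows that $\|x'\|_t=O(1)$ and that
\[
A_t^{k+1}x=\sum_{i=0}^kA_t^iL^{k-i}(t\eta x)
\]
has norm $O(t^{1/2})$.

Let $K_t$ be the space $K$ for $A_t$. Lemma \ref{kaehler} and Proposition \ref{gap} give $\|y\|_t\leq C\|\tau y\|_t$ on $K_t$. Let $y_t,y_t'$ be the components of $\delta g,\delta g'$ in $K_t$. The complement $\delta\tau U_2$ is annihilated by $\tau$, so it pairs trivially with $\delta U_1$. Hence $\tau y_t=-x$, $\tau y'_t=-x'$ and
\[
\langle g,A_t^kx\rangle=-\langle y_t,A_t^ky_t\rangle,\qquad\langle g,x'\rangle=-\langle y_t,y_t'\rangle.
\]
Since $K_t$ is stable under $A_t$, we get $\|A_t^{k+1}y_t\|_t=O(t^{1/2})$ and $\|y'_t\|_t=O(1)$.

The primitive part of $U_2^{p-1}$ is the kernel of $A_t^{k+1}$. On each of the other Lefschetz components, this map multiplies norms by a non-zero constant independent of $t$. So the non-primitive part of $y_t$ tends to zero in norm. We conclude that
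\[
(-1)^p\langle g,L^kx\rangle=\lim_{t\to0}(-1)^{p-1}\langle y_t,A_t^ky_t\rangle=k!\lim_{t\to0}\|y_t\|_t^2\geq0.
\]
If the limit is zero, then $|\langle g,x'\rangle|\leq\|y_t\|_t\|y_t'\|_t$ tends to zero.
\end{proof}

\section{Vertical cycles}\label{sec local}

In this section, $\Xcal$ is regular, flat and projective of relative dimension $n$ over $\Z_v$, with special fibre $Y$ and ample line bundle $L$. We take $\kappa=\overline{\mathbb F}_v$ and we prove Theorem \ref{A}.

\begin{art}
We use intersection theory over $\Z_v$ with rational coefficients \cite[Chapters 18, 20]{Fu}. Every $z\in\CH^p(\Xcal)_\Q$ is of the form $\ch_p(E)$ with $E\in K_0(\Xcal)_\Q$. Its intersection number with a vertical cycle $g'$ of dimension $p$ is $z\cdot g'=\deg(\ch_p(E)\cap g')$. We call $z$ \emph{flat} if its pull-back to every smooth projective $\kappa$-variety mapping to $Y$ is homologically trivial. This holds if $z$ vanishes in $H^{2p}(Y_\kappa,\Q_\ell)$. A vertical cycle $g$ of codimension $p$ is \emph{primitive} if $L^{k+1}g$ is flat.
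\end{art}

\begin{thm}\label{local}
Let $g$ be a primitive vertical cycle. Then $Q_v(g):=(-1)^pL^kg\cdot g\geq0$. Equality holds if and only if $g\cdot g'=0$ for every vertical cycle $g'$ of codimension $n+1-p$.
\end{thm}

\begin{proof}
We may assume that $\Xcal$ is connected. We fix $g'$ and we express the classes of $g$ and $g'$ by Chern characters of finitely many vector bundles.

\emph{First step: A finite splitting cover.} We argue as in \cite[Lemma 3.1]{KV}. Let $F\to\Xcal$ be the product of the flag bundles of these vector bundles, of relative dimension $f$, with a projective embedding. Vanishing on a subvariety of positive dimension imposes at least $e+1$ conditions on forms of degree $e$. For $e\geq n$, a general form over $\kappa$ therefore vanishes on no positive-dimensional component of any fibre over $Y_\kappa$. We repeat this $f$ times and we lift the forms to a finite unramified extension of $\Z_v$. Their common zero locus surjects onto $\Xcal$ and has finite fibres over the closed points, so it is finite over $\Xcal$. Let $\Xcal_1$ be an integral component which dominates $\Xcal$. On $\Xcal_1$, the bundles have filtrations with invertible quotients, and $L$ is still ample. Let $M_1,\dots,M_s$ be positive rational multiples of the Chern roots, so small that $L+\sum\varepsilon_iM_i$ is ample for $|\varepsilon_i|\leq1$.

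\emph{Second step: A semistable alteration.} By \cite[Theorem 6.5]{dJ}, there is an alteration $\Xcal'\to\Xcal_1$ with $\Xcal'$ projective and strictly semistable over a finite extension of $\Z_v$. Let $\eta$ be ample on $\Xcal'$ and let $Y_i$ be the components of its special fibre. We put $Y_I:=\bigcap_{i\in I}Y_i$ and
\[
U_m:=\bigoplus_{|I|=m}N(Y_{I,\kappa}).
\]
Let $\delta$ be the alternating sum of the restriction maps. Then $\tau$ is the alternating sum of the Gysin maps. For $m\geq2$, the off-diagonal terms of $\delta\tau+\tau\delta$ cancel by transversal base change. The diagonal terms are multiplication by the class of the principal divisor $\sum Y_i$, so they vanish. Thus we have a system. By Proposition \ref{package}, the operators $L,\eta,M_i$ satisfy the assumption in \ref{nef}.

The map $\Xcal'\to\Xcal$ is a local complete intersection morphism. The refined pull-back of $g$ is vertical, so it is the push-forward of classes $g_i\in\CH^{p-1}(Y_i)_\Q$. They define $\tilde g\in U_1^{p-1}$. The restriction of this pull-back to $Y_i$ is the Gysin image of $\sum_{j\neq i}(g_j-g_i)|_{Y_{ij}}$. So these restrictions form the element $x=-\tau\delta\tilde g$. By the first step, $x$ is a polynomial in the $M_i$ applied to $1\in U_1^0$. Since $g$ is primitive, $L^{k+1}x=0$. In the same way, $g'$ gives $\tilde g'$ and $x'$.

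By the projection formula, $\langle\tilde g,L^kx\rangle$ and $\langle\tilde g,x'\rangle$ are positive multiples of $L^kg\cdot g$ and $g\cdot g'$. The inequality and the necessity of the condition for equality follow from Theorem \ref{linear}. For sufficiency, take $g'=L^kg$.
\end{proof}

\begin{cor}\label{bound}
The form $Q_v$ is non-negative on the real span of the primitive vertical cycles. For every vertical $g'$, there is a constant $C$ with $|g\cdot g'|\leq C\,Q_v(g)^{1/2}$ on this span.
\end{cor}

\begin{proof}
The pairing of vertical cycles is rational and factors through $H^{2p}(Y_\kappa,\Q_\ell)$, so it has finite rank. Modulo its kernel, the primitive cycles form a finite-dimensional rational space. By Theorem \ref{local}, $Q_v$ is positive definite on it.
\end{proof}

\section{Algebraically trivial cycles}\label{sec global}

In this section and the next, $\Xcal$ and $\hat L$ are as in the introduction. We combine Theorem \ref{local} with the archimedean theory and with N\'eron--Tate heights to prove Theorem \ref{B}.

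\begin{art}
We use arithmetic Chow groups as in \cite{GS1,GS3}, with the usual maps $a$ and $\omega$. We write $x\cdot y$ for arithmetic intersection numbers. Let $\nu(x)$ be the collection formed by the generic fibre $x_\Q\in\CH^*(X)_\R$, the curvature $\omega(x)$ and, for every prime $v$, the class of $x$ on $\Xcal_{\Z_v}$ modulo the real span of the flat classes. Then $L$ acts on such collections and $\nu(\hat Lx)=L\nu(x)$. We call $x\in\Acal^p$ \emph{locally primitive} if $L^{k+1}\nu(x)=0$. This holds if $\hat L^{k+1}x=0$. Hence the following result contains Theorem \ref{B}.
\end{art}

\begin{thm}\label{global}
Every locally primitive $x\in\Acal^p$ satisfies $Q(x)\geq0$. For each $y\in\Acal^{n+1-p}$, there is a constant $C$ with $|x\cdot y|\leq C\,Q(x)^{1/2}$ for all such $x$. If $Q(x)=0$, then the curvature of $x$ and its Abel--Jacobi class with real coefficients vanish.
\end{thm}

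\begin{proof}
\emph{First step: A flat lift.} This follows the usual comparison of the height pairing with N\'eron--Tate heights (see \cite{Be,Ku3}). We write $x_\Q=\Gamma_*D$. Here $B$ is a smooth projective curve over $\Q$, not necessarily connected, $\Gamma\in\CH^p(B\times X)_\Q$, and $D\in J(\Q)\otimes\R$ for $J:={\rm Pic}^0(B)$. On a regular model $\Ccal$ of $B$, we lift $D$ to a real combination $\hat D$ of hermitian line bundles with curvature zero and with degree zero on all vertical curves.

The scheme $\Ccal\times\Xcal$ has smooth generic fibre. On it, we use the arithmetic Chow homology of \cite[\S2]{GS2}, with its cap products and projection formula. We lift $\Gamma$ to $\hat\Gamma$ and put
\[
x^\flat:={\rm pr}_{2*}({\rm pr}_1^*\hat D\cap\hat\Gamma).
\]
This class has generic fibre $x_\Q$ and curvature zero. The line bundles in $\hat D$ are torsion on each closed fibre of $\Ccal$, because the residue fields are finite. Refined pull-back commutes with push-forward, so $x^\flat$ is flat at every prime. The projection formula and \cite{Fa,Hr} give
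\begin{equation}\label{NT}
x^\flat\cdot y=-\langle D,\Gamma^t_*y_\Q\rangle_{\rm NT}\qquad(y\in\Acal^{n+1-p}).
\end{equation}
We have $x=x^\flat+\sum_vg_v+a(\alpha)$ with finitely many real vertical cycles $g_v$ and a smooth form $\alpha$. We decompose $y$ in the same way. By \eqref{NT}, summands of different kinds or over different primes are orthogonal. Each summand of $x$ is locally primitive. So it is enough to prove the claims for each kind separately.

\emph{Second step: The local summands.} For $g_v$, we use Corollary \ref{bound}, noting that $y$ involves only finitely many primes. At infinity, we consider the forms $dd^c\alpha$ with the pairing $\frac12\int\alpha\wedge dd^c\alpha'$. K\"unnemann proved that $L^k$ maps those of type $(p,p)$ bijectively onto those of type $(n+1-p,n+1-p)$, for every $p\leq(n+1)/2$. He also proved that $Q(a(\alpha))>0$ if $dd^c\alpha$ is non-zero and annihilated by $L^{k+1}$ (\cite[Lemma 10.4]{Ku1}, \cite[Theorem 1.2]{Ku2}). By the resulting Lefschetz decomposition, pairing with $y$ is given by the bilinear form of $Q$ and a fixed primitive form. The bound follows from the Cauchy--Schwarz inequality.

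\emph{Third step: The flat summand.} Let $J_0$ be the identity component of the kernel of the map from $J(\C)$ to the intermediate Jacobian induced by $L^{k+1}\Gamma$. It is an abelian subvariety, so it is defined over $\overline\Q$. Since $L^{k+1}x_\Q=0$, we have $D\in J_0(\overline\Q)\otimes\R$. For $\beta\in{\rm Lie}\,J_0\subseteq H^{0,1}(B(\C))$, the class $\Gamma_*\beta\in H^{p-1,p}(X(\C))$ is primitive.

By \eqref{NT}, $Q(x^\flat)=(-1)^{p-1}\langle D,\Gamma_*^tL^k\Gamma_*D\rangle_{\rm NT}$. This is the canonical height of $D$ for the N\'eron--Severi class on $J_0$ whose hermitian form is
\[
H(\beta)=(-1)^{p}\,i\int_{X(\C)}\Gamma_*\beta\wedge\overline{\Gamma_*\beta}\wedge L^k.
\]
By the classical Hodge--Riemann relations, $H(\beta)$ is a fixed positive multiple of the squared Hodge norm of $\Gamma_*\beta$. Hence the height is non-negative. It vanishes exactly on the real span of the kernel of the Abel--Jacobi map.

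Finally, we write $y_\Q=\Gamma'_*D'$. Then $x^\flat\cdot y=-\langle\Gamma'^t_*\Gamma_*D,D'\rangle_{\rm NT}$. We have $\|\Gamma'^t_*\Gamma_*\beta\|^2\leq cH(\beta)$ with a constant $c$ independent of $x$. The same inequality holds for the associated canonical heights. So the height of $\Gamma'^t_*\Gamma_*D$ is at most $c\,Q(x^\flat)$, and the Cauchy--Schwarz inequality gives the bound.
\end{proof}

\section{The inequality of Gillet and Soul\'e}\label{sec GS}

In this section, we prove Theorem \ref{C} and we give examples.

\begin{art}
Multiplying the metric by $e^{-\sigma}$ replaces $\hat L$ by $\hat L_\sigma=\hat L+\sigma F$, where $F^2=0$ and $F\cdot y=\deg(y_\Q)$ for $y$ of codimension $n$. We denote the corresponding quadratic form by $Q_\sigma$. The action of $\hat L_\sigma$ on the collections $\nu(x)$ does not depend on $\sigma$.
\end{art}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\hat L_\sigma^{k+1}x=0$. The cohomology class of $x_\Q$ is annihilated by $L^{k+1}$. So it equals $x_0+Lx_1$ with primitive classes $x_0,x_1$ of degrees $2p$ and $2p-2$. By assumption and by averaging over Galois conjugates, both lie in the real span of the classes of cycles on $X$. On these finite-dimensional spans, we fix linear lifts $x_i\mapsto\hat x_i$ to the arithmetic Chow groups and a norm $|\ |$ for the pairs $z=(x_0,x_1)$. Then
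\[
x=\hat x_0+\hat L_\sigma\hat x_1+b
\]
with $b\in\Acal^p$. Since $x$ is orthogonal to $\hat L_\sigma\hat x_1$ for $Q_\sigma$, we get
\begin{align*}
Q_\sigma(x)&=Q_\sigma(\hat x_0+b)-Q_\sigma(\hat L_\sigma\hat x_1)\\
&=Q(\hat x_0+b)-Q(\hat L\hat x_1)+\sigma\Bigl(k(-1)^p\!\int x_0^2L^{k-1}+(k+2)(-1)^{p-1}\!\int x_1^2L^{k+1}\Bigr).
\end{align*}
For $k=0$, we have $x_0=0$ and the first integral is omitted. By the Hodge--Riemann relations on $X(\C)$, the coefficient of $\sigma$ is at least $c|z|^2$ with $c>0$. It remains to show that $Q(\hat x_0+b)\geq-C|z|^2$ with $C$ independent of $x$ and $\sigma$.

The class $b$ solves the equation
\[
L^{k+1}\nu(b)=-L^{k+1}\nu(\hat x_0)-L^{k+2}\nu(\hat x_1),
\]
which does not involve $\sigma$. On the space of pairs $z$ for which it has a solution in $\Acal^p$, we choose a solution $b_1(z)$ depending linearly on $z$. Then $b_0:=b-b_1(z)$ is locally primitive. The class $y(z):=\hat L^k(\hat x_0+b_1(z))$ has homologically trivial generic fibre, so it lies in $\Acal^{n+1-p}$. We apply Theorem \ref{global} to the images under $y$ of a basis and get
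\[
Q(\hat x_0+b)=Q(\hat x_0+b_1)+2(-1)^pb_0\cdot y+Q(b_0)\geq-C_1|z|^2-2C_2|z|\,Q(b_0)^{1/2}+Q(b_0).
\]
The right hand side is at least $-(C_1+C_2^2)|z|^2$.
\end{proof}

\begin{cor}
The conclusion of Theorem \ref{C} holds for every regular projective model of $X$ in the following cases:
\begin{itemize}
\item[(i)] $p=2$, and $\CH_0(X_\C)_\Q$ is supported on a surface;
\item[(ii)] $p$ is arbitrary, and the Chow motive of $X_{\overline\Q}$ is a direct summand of a sum of Tate twists of motives of surfaces.
\end{itemize}
\end{cor}

\begin{proof}
In (i), the decomposition of the diagonal of Bloch--Srinivas \cite{BS} and its transpose factor cycles of codimension two and of dimension one through divisors and zero-cycles. For these, homological and algebraic equivalence agree. The Lefschetz components are algebraic by the Lefschetz theorem on $(1,1)$-classes. In (ii), the same two facts, applied to the surfaces, give the equality of the equivalences and the Hodge conjecture for $X$ in all codimensions.
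\end{proof}

\begin{thebibliography}{BGS2}
\bibitem[AHL]{AHL} O. Amini, J. Huh, M. Larson, \emph{A decomposition theorem for Lefschetz modules}, preprint (2025).
\bibitem[Anc]{Anc} G. Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. 223 (2021).
\bibitem[An]{An} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Be]{Be} A. Beilinson, \emph{Height pairing between algebraic cycles}, Lecture Notes in Math. 1289 (1987).
\bibitem[BGS1]{BGS1} S. Bloch, H. Gillet, C. Soul\'e, \emph{Non-archimedean Arakelov theory}, J. Algebraic Geom. 4 (1995).
\bibitem[BGS2]{BGS2} S. Bloch, H. Gillet, C. Soul\'e, \emph{Algebraic cycles on degenerate fibers}, in: Arithmetic geometry (Cortona, 1994), Cambridge Univ. Press, 1997.
\bibitem[BS]{BS} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
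\bibitem[Ca]{Ca} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008).
\bibitem[CK]{CK} E. Cattani, A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).
\bibitem[CKS]{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[dCM]{dCM} M. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).
\bibitem[De1]{De1} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).
\bibitem[De2]{De2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
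\bibitem[Fa]{Fa} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
\bibitem[GS1]{GS1} H. Gillet, C. Soul\'e, \emph{Arithmetic intersection theory}, Publ. Math. IH\'ES 72 (1990).
\bibitem[GS2]{GS2} H. Gillet, C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).
\bibitem[GS3]{GS3} H. Gillet, C. Soul\'e, \emph{Arithmetic analogs of the standard conjectures}, Proc. Sympos. Pure Math. 55, Part 1 (1994).
\bibitem[GK]{GK} W. Gubler, K. K\"unnemann, \emph{A tropical approach to nonarchimedean Arakelov geometry}, Algebra Number Theory 11 (2017).
\bibitem[GN]{GN} F. Guill\'en, V. Navarro Aznar, \emph{Sur le th\'eor\`eme local des cycles invariants}, Duke Math. J. 61 (1990).
\bibitem[Hr]{Hr} P. Hriljac, \emph{Heights and Arakelov's intersection theory}, Amer. J. Math. 107 (1985).
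\bibitem[KM]{KM} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[Kl]{Kl} S. Kleiman, \emph{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.
\bibitem[KV]{KV} A. Kresch, A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).
\bibitem[Ku1]{Ku1} K. K\"unnemann, \emph{Arakelov Chow groups of abelian schemes, arithmetic Fourier transform, and analogues of the standard conjectures of Lefschetz type}, Math. Ann. 300 (1994).
\bibitem[Ku2]{Ku2} K. K\"unnemann, \emph{Some remarks on the arithmetic Hodge index conjecture}, Compositio Math. 99 (1995).
\bibitem[Ku3]{Ku3} K. K\"unnemann, \emph{Higher Picard varieties and the height pairing}, Amer. J. Math. 118 (1996).
\bibitem[Ku4]{Ku4} K. K\"unnemann, \emph{The K\"ahler identity for bigraded Hodge--Lefschetz modules and its application in non-archimedean Arakelov geometry}, J. Algebraic Geom. 7 (1998).
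\bibitem[Ma]{Ma} M. Marshall, \emph{Positive polynomials and sums of squares}, Amer. Math. Soc., 2008.
\bibitem[Mo]{Mo} A. Moriwaki, \emph{Hodge index theorem for arithmetic cycles of codimension one}, Math. Res. Lett. 3 (1996).
\bibitem[OA]{OA} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026).
\bibitem[YZ]{YZ} X. Yuan, S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017).
\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Standard conjectures and height pairings}, arXiv:2009.07089.
\end{thebibliography}

\end{document}
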